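\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Sk}{\mathrm{Sk}}

\begin{document}

\title{Correcting a Growing Number of Insertions and Deletions in Polynomial Time
with Redundancy Coefficient $3+\eps$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a fixed number $t$ of insertions and deletions, recent binary codes with
polynomial-time algorithms reach, and slightly improve on, the Gilbert--Varshamov
redundancy $2t\log n$. The degree of the polynomial, however, grows with $t$. When $t$
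grows with $n$, the best known efficient codes have redundancy $O(t\log n)$ with an
unspecified constant. We construct, for every $\eps>0$ and all $t\le n/3$, binary codes
that correct $t$ insertions and deletions with redundancy
$(3+\eps)t\log n+O_\eps(\log n)$. Encoding and decoding are deterministic, and they run in
time bounded by a polynomial in $n$ that depends only on $\eps$. Substitutions can be
corrected as well, at a cost of $(4+\eps)\log n$ bits each. For unbounded $t=n^{o(1)}$, our
redundancy is within a factor $3/2+\eps$ of the best known existence bound; we do not close
this remaining gap. The construction cuts a string into blocks so that an insertion or
deletion changes at most three of them, and it hashes the blocks to labels that are too
short to be distinct. We show that the encoder can certify that the label collisions form
small trees, and that a local search then undoes almost all of the errors.
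\end{abstract}

\section{Introduction}

Insertions and deletions shift all the symbols that follow them, which makes them much
harder to correct than substitutions. They arise in DNA-based data storage and in file
synchronization, and in both settings one expects longer strings to suffer more errors.
It is therefore natural to ask for codes whose algorithms remain efficient when the number
of errors $t$ grows with the length $n$.

Levenshtein's counting arguments~\cite{Lev66} show that, for $t=n^{o(1)}$, the optimal
redundancy of a binary code correcting $t$ insertions and deletions lies between
$(1-o(1))t\log n$ and $(2+o(1))t\log n$. We call the factor in front of $t\log n$ the
\emph{redundancy coefficient}. For fixed $t$, a long line of work has lowered the redundancy
of explicit codes to about $8t\log n$~\cite{SB21}, $4t\log n$~\cite{SGB20},
$2t\log n$~\cite{GSY26,BWHV26,XC26}, and $(2t-1)\log n$~\cite{EG26b}. These results are
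stated for constant $t$. The constructions that reach coefficient $2$ rest on hashing a
string apart from its roughly $n^{2t}$ confusable neighbors, and searching over those
neighbors is not possible in polynomial time once $t$ is unbounded.

For growing $t$, the state of the art is the code of Cheng, Jin, Li, and Wu~\cite{CJLW22},
whose redundancy is $O(t\log n)$ with an unspecified constant. To our knowledge, no small
coefficient has been established for codes whose running time is polynomial in both $n$ and
$t$. This paper shows that every coefficient larger than $3$ is achievable.

\subsection{The Model}

All strings are binary, and logarithms are taken to base $2$. An \emph{indel} is the
insertion or deletion of one symbol. We write $d(u,v)$ for the least number of indels that
turn $u$ into $v$. A \emph{substring} consists of consecutive symbols. We regard it as
sitting at a specific position, so that it makes sense for two substrings to overlap. The
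\emph{redundancy} of a code is its block length minus its number of message bits.

The following definition lets us treat indels and substitutions together.

\begin{definition}[Weight of an error pattern]
An error pattern consisting of $t$ indels and $s$ substitutions, in any order and at
arbitrary positions, has \emph{weight} $3t+4s$. A code \emph{corrects weight $T$} if its
decoder returns the message whenever the codeword is corrupted by a pattern of weight at
most $T$.
\end{definition}

\subsection{Our contributions}

Our main result concerns indels.

\begin{theorem}[Codes for a growing number of indels]\label{thm:indels}
For every $\eps\in(0,1)$ there is a constant $C$ with the following property. For all
$n\ge C$ and $1\le t\le n/3$, there is a binary code with $n-1$ message bits that corrects
$t$ indels and has redundancy at most
\[
(3+\eps)\,t\log n+C\log n .
\]
The encoder and decoder are deterministic, need no precomputed data, and run in time $n^C$.
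\end{theorem}

The constant $C$ does not depend on $t$. Theorem~\ref{thm:indels} is the case $T=3t$ of the
next statement, applied with $\eps/3$ in place of $\eps$.

\begin{theorem}[Codes for indels and substitutions]\label{thm:main}
For every $\eps\in(0,1)$ there is a constant $C$ with the following property. For all
$n\ge C$ and $3\le T\le n$, there is a binary code with $n-1$ message bits that corrects
weight $T$ and has redundancy at most $(1+\eps)T\log n+C\log n$. The encoder and decoder
are deterministic, need no precomputed data, and run in time $n^C$.
\end{theorem}

In particular, a total of $t$ insertions, deletions, and substitutions can be corrected
with redundancy $(4+\eps)t\log n+O_\eps(\log n)$.

These theorems do not reach the Gilbert--Varshamov coefficient $2$, and we leave open
whether it can be attained in time polynomial in $n$ and $t$. For constant $t$, the codes
cited above have smaller redundancy than ours. For $t=n^{\gamma}$, the existence bound is
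$(2+o(1))t\log(n/t)$, which our redundancy exceeds by a factor close to $3/(2-2\gamma)$.

\paragraph{Three changed blocks per indel}
We cut a string at short patterns called anchors. They are designed so that an indel can
create or destroy a cut, but can never do both or move one. An indel then changes the
multiset of blocks in at most three elements. If each block is hashed to a $q$-bit label, a
BCH syndrome of about $3tq$ bits lets the decoder learn the labels of the original string.
Labels that are distinct for all blocks require $q\approx2\log n$, which gives
coefficient $6$.

\paragraph{Labels that collide}
We take $q\approx(1+2/K)\log n$ for a large constant $K$. Polynomially many labels now
collide, and an adversary can aim every error at a collision. Still, the graph formed by
the collisions is a forest with components of size at most $K$, and the encoder can check
this in time $n^{O(K)}$. We show that a local search over $K$ places at a time then repairs
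the received string everywhere except in $O_K(t/\sqrt{\log n}+1)$ short stretches. Removing
those takes only $o(t\log n)+O_K(\log n)$ further bits.

\subsection{Related work}

\paragraph{A fixed number of errors}
Brakensiek, Guruswami, and Zbarsky~\cite{BGZ18} gave the first efficient codes with
redundancy $O_t(\log n)$, and Guruswami and H{\aa}stad~\cite{GH21} reached about $4\log n$
for two deletions. Redundancy $2t\log n$, up to lower-order terms, was obtained for every
fixed $t$ in~\cite{GSY26,BWHV26,XC26}. En Gad showed that $(2t-1)\log n+O_t(\log\log n)$
bits suffice~\cite{EG26a}, and later made this explicit~\cite{EG26b}. The latter paper also
uses a test that rules out cycles and large components in an auxiliary graph. That graph
records overlaps among conflicts of $2t$ edits each, whereas ours records collisions
between two labels and does not depend on $t$. We borrow the counting method of Gabrys,
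Singhvi, and Yaakobi~\cite{GSY26} to encode into our set of structured strings.

\paragraph{A growing number of errors}
Belazzougui~\cite{Bel15} obtained efficient codes with redundancy $O(t^2+t\log^2n)$.
Haeupler~\cite{Hae19} and Cheng, Jin, Li, and Wu~\cite{CJLW22} obtained
$O(t\log^2(n/t))$, and the latter work also gives the $O(t\log n)$ bound mentioned above.
Our last decoding step halves pieces of the string level by level and matches them
monotonically. It adapts the method of~\cite{IMS05,CJLW22,Hae19} so that a match may
contain several errors.

\paragraph{Blocks, signatures, and set reconciliation}
Cutting a string at content-defined positions and reconciling hashes of the pieces is a
familiar approach to file synchronization; see, e.g.,~\cite{ST19}. Syndromes were used to
reconcile sets in~\cite{MTZ03,DORS08}. To recover the order of blocks, we protect a table
in which the signature of each block points to the next one. Tables of this kind appear
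in~\cite{CJLW22} and in the codes of Chen, Milenkovic, Ribeiro, and Sima~\cite{CMRS26} for
context-dependent deletions. Our anchors are a variant of the classical non-overlapping
words that start with a run of zeros~\cite{Gil60}. Our count of collision patterns resembles
the analysis of cuckoo hashing~\cite{PR04}, and our local search is in the spirit of
bit-flipping decoders~\cite{SS96}.

\subsection{Organization}

Section~\ref{sec:blocks} introduces anchors, blocks, and the structured strings that we
encode into. Section~\ref{sec:hash} constructs the labels. Section~\ref{sec:search}
analyzes the local search, and Section~\ref{sec:cleanup} removes the errors that it leaves
behind. Theorem~\ref{thm:main} is proved in Section~\ref{sec:code}. The encoding into
structured strings is described in the Appendix.

\section{Anchors, blocks, and structured strings}\label{sec:blocks}

From now on, $K\ge2$ is a fixed integer and $n$ is large enough in terms of $K$. All
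asymptotic estimates are uniform in $T$.

\subsection{Alignments and sketches}

An \emph{alignment} of $u$ and $v$ is an order-preserving matching between equal symbols of
the two strings. Its \emph{cost} is the total number of unmatched symbols, and $d(u,v)$ is
the least possible cost. A substring is \emph{intact} if its symbols are matched to
consecutive symbols of the other string. We use two elementary facts about an alignment of
cost $e$.

\begin{enumerate}
\item[(F1)] Among pairwise disjoint substrings of one of the strings, at most $e$ are not
intact. Indeed, each of these contains an unmatched symbol, or has one between the partners
of two of its consecutive symbols.
\item[(F2)] A factorization $v=v_1\cdots v_J$ induces a factorization $u=u_1\cdots u_J$.
For $j\ge2$, cut $u$ just before the partner of the first matched symbol of
$v_j\cdots v_J$, or at the end of $u$ if there is no such symbol. The alignment splits into
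alignments of $u_j$ and $v_j$ whose costs add up to $e$. We call $u_j$ the \emph{source} of
$v_j$. If $j\ge2$ and $v_j$ begins with an intact substring, then $u_j$ begins with a copy
of it.
\end{enumerate}

We also need two known results. The first is the syndrome of a binary BCH code of length
$2^{b+1}-1$ and designed distance $2R+1$. For $R\ge2^b$, one stores the indicator vector
instead.

\begin{lemma}[Set sketches, see \cite{DORS08}]\label{lem:bch}
For integers $b\ge1$ and $R\ge0$, every set $A\subseteq\bits^b$ has a sketch $\Sk_R(A)$ of
$R(b+1)$ bits from which $A$ can be recovered, given any set $A'$ with
$|A\triangle A'|\le R$. Sketching and recovery take time polynomial in $2^b$ and $R$.
\end{lemma}

\begin{lemma}[\cite{CJLW22,Hae19}]\label{lem:inner}
For integers $D\ge1$ and $m\ge4D$, there is a binary code with $m$ message bits and
redundancy $O(D\log^2(m/D))$ that corrects $D$ indels. It has deterministic encoding and
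decoding algorithms that run in time polynomial in $m$.
\end{lemma}

\subsection{Anchors and blocks}

\begin{definition}[Anchors and blocks]
Let $L\ge16$ and $r=\lceil\log L\rceil+1$. An \emph{$L$-anchor} is a string $0^{2r}\beta$ of
length $L$ in which $\beta$ begins with $11$, ends with $11$, and does not contain $0^r$.
The \emph{$L$-blocks} of a string are the nonempty pieces obtained by cutting it just
before every occurrence of an $L$-anchor.
\end{definition}

The next lemma is the source of the weights $3$ and $4$.

\begin{lemma}\label{lem:three}
Distinct occurrences of $L$-anchors in a string are disjoint. Moreover, the symmetric
difference of the multisets of $L$-blocks of $u$ and $v$ has size at most
\begin{enumerate}
\item[(a)] $3$, if $v$ is obtained from $u$ by one indel;
\item[(b)] $4$, if $v$ is obtained from $u$ by one substitution;
\item[(c)] $\lceil t/L\rceil+2$, if $v$ is obtained from $u$ by appending at most $t$
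symbols.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a string a \emph{weak anchor} if it has the form $0^z\beta'$, where $z\ge2r-1$ and
$\beta'$ begins with $1$, ends with $1$, and does not contain $0^{2r-1}$. Every anchor is a
weak anchor. So is every string obtained from an anchor by one deletion, since merging two
runs of zeros in $\beta$ gives at most $2r-2$ zeros.

We claim that \emph{two overlapping weak anchors have their first $1$ at the same
position}. Suppose that these positions are $i<i'$. The leading zeros of the second weak
anchor cannot cover position $i$, so they lie to its right. If they started inside the
first weak anchor, they would lie entirely in its part $\beta'$, because that part ends
with $1$. This is impossible, as $\beta'$ does not contain $0^{2r-1}$. The two weak anchors
are therefore disjoint, which proves the claim. In particular, two overlapping anchors
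coincide.

For (a), we may assume by symmetry that $v$ is obtained by deleting one symbol of $u$. The
anchors of $u$ that avoid this symbol correspond to the anchors of $v$ that do not straddle
the resulting gap. Cutting at these common anchors splits $u$ and $v$ into identical
pieces, except for one pair $U,V$. By disjointness, $u$ has at most one further anchor $A$,
which contains the deleted symbol and lies in $U$. Likewise, $v$ has at most one further
anchor $B$, which straddles the gap and lies in $V$.

If $A$ or $B$ does not exist, then $U$ and $V$ have at most three blocks in total. Suppose
that both exist, and write $U=U_1U_2$ and $V=V_1V_2$, with the cuts before $A$ and $B$.
What remains of $A$ in $v$ is a weak anchor that contains a symbol next to the gap, so it
overlaps $B$. By the claim, the two have the same first $1$. If the deleted symbol is one
of the leading zeros of $A$, this gives $U_2=V_2$. Otherwise it gives $U_1=V_1$. In both
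cases the symmetric difference has size at most $2$.

For (b), cut at the anchors that avoid the substituted position. Again only one pair of
pieces differs, and each of them consists of at most two blocks.

For (c), the new anchors are disjoint and end among the last $t$ symbols, so there are at
most $\lceil t/L\rceil$ of them. Hence the last block of $u$ is replaced by at most
$\lceil t/L\rceil+1$ blocks, and nothing else changes.
\end{proof}

\begin{example}
For $L=16$, the string $A=0^{10}110011$ is an anchor. The string $u=1\,A\,0^{9}110011$ has
two blocks. Deleting a leading zero of $A$ leaves a single block, so the bound in (a) is
attained. Changing the last symbol of $A$ to $0$ destroys $A$ and creates an anchor that
starts at the changed symbol. Both blocks change, so the bound in (b) is attained.
\end{example}

\subsection{The structured strings}

Put $W(L)=2^{10}L^3\lceil\log n\rceil$, and define
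\begin{align*}
\rho&=\lceil\sqrt{\log n}\,\rceil, & L_1&=(4\rho+1)\ell, & W_1&=W(L_1),\\
\ell&=\lceil2\log n\rceil+2, & L_2&=(2\rho+2)W_1, & W_2&=W(L_2).
\end{align*}
All of these are at most polylogarithmic in $n$. Anchors and blocks are called \emph{fine}
if $L=L_1$ and \emph{coarse} if $L=L_2$. Let $\cS$ be the set of strings $x\in\bits^n$ with
the following properties:
\begin{enumerate}
\item[(S1)] The substrings of $x$ of length $\ell$ are pairwise distinct as strings.
\item[(S2)] For $i=1,2$, every substring of $x$ of length $W_i$ contains an $L_i$-anchor.
\end{enumerate}
By (S2), every $L_i$-block of $x$ has length at most $W_i$. The following lemma is proved
in the Appendix.

\begin{lemma}\label{lem:struct}
There is an injective map from $\bits^{n-1}$ to $\cS$ that can be computed, and inverted on
its image, in deterministic polynomial time.
\end{lemma}

We will use two consequences of (S1) and (S2).

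\begin{lemma}\label{lem:locate}
Let $x\in\cS$, and let $X$ and $X'$ be substrings of $x$.
\begin{enumerate}
\item[(a)] If some string $c$ with $|c|\ge L_1$ is within distance $2\rho$ of both $X$ and
$X'$, then $X$ and $X'$ overlap.
\item[(b)] If $d(X,Y)\le e$ and $Y$ contains at most $a$ fine anchors, then
$|X|<(a+e+1)W_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), note that $c$ has $4\rho+1$ disjoint substrings of length $\ell$. By (F1), one of
them is intact in optimal alignments with both $X$ and $X'$. By (S1), its two copies occupy
the same position of $x$.

For (b), if $X$ were longer it would contain $a+e+1$ disjoint fine anchors. By (F1), at
least $a+1$ of them would be intact and would therefore occur in $Y$.
\end{proof}

\section{Short labels with sparse collisions}\label{sec:hash}

Fix $x\in\cS$. In this section we choose two hash functions that depend on $x$. The first
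has no collisions on the strings that matter to us. The second is shorter, and we only
control the shape of its collisions.

For $0\le p\le n/L_2$, let \emph{region $p$} be the substring of $x$ at positions
$pL_2+1,\dots,(p+2)L_2$, truncated at the end of $x$. A substring of length at most $L_2$
that is preceded by $i$ symbols lies in region $\lfloor i/L_2\rfloor$. Let $M$ be the least
integer such that $w_0=2^M\lceil\log n\rceil\ge W_2$, so that $M=O(\log\log n)$. Define
\begin{align*}
\cU_p&=\{c:\ d(c,X)\le2\rho\text{ for some substring $X$ of region $p$}\},\\
\cU&=\{c:\ d(c,X)\le2\rho\text{ for some substring $X$ of $x$ with }|X|\le2w_0\}.
\end{align*}
Note that $\cU_p\subseteq\cU$. Only $(\log n)^{O(\rho)}=n^{o(1)}$ strings lie within
distance $2\rho$ of a given string of polylogarithmic length. Hence $|\cU_p|\le n^{o(1)}$
and $|\cU|\le n^{1+o(1)}$, and these sets can be listed in polynomial time.

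Let $\mathbb{F}$ be the field with $2^{\lceil3\log n\rceil}$ elements, viewed as bit
strings, and put $q=\lceil(1+2/K)\log n\rceil$. For $\alpha\in\mathbb{F}$ and a polynomial
$f$ over $\mathbb{F}$ of degree less than $2K$, define
\[
g(c)=\alpha^{|c|}+\sum_{i=1}^{|c|}c_i\alpha^{i-1},
\qquad
h(c)=\text{the first $q$ bits of }f(g(c)).
\]
We call $h(c)$ the \emph{label} of $c$.

\begin{definition}[Sparse labels]\label{def:sparse}
A \emph{collision pattern of size $j$ on $m$ regions} is a list of pairs
$(c_1,c_1'),\dots,(c_j,c_j')$ such that:
\begin{enumerate}
\item $h(c_i)=h(c_i')$ for every $i$;
\item the strings $c_1,\dots,c_j$ are distinct, and differ from all of $c_1',\dots,c_j'$;
\item all the strings lie in the union of at most $m$ of the sets $\cU_p$.
\end{enumerate}
The function $h$ is \emph{sparse for $x$} if there is no collision pattern of size $j$ on
$j$ regions for any $1\le j\le K$, and none of size $K$ on $K+1$ regions.
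\end{definition}

\begin{lemma}\label{lem:hash}
Given $x\in\cS$, one can find in deterministic time $n^{O(K)}$ a pair $(\alpha,f)$ for which
$g$ is injective on $\cU$ and $h$ is sparse for $x$.
\end{lemma}

\begin{proof}
Distinct strings of $\cU$ define distinct polynomials in $\alpha$ of polylogarithmic
degree. So $g$ fails to be injective on $\cU$ for at most $n^{2+o(1)}<|\mathbb{F}|$ values
of $\alpha$. Fix any other value.

Now choose $f$ uniformly at random. The labels of any $2K$ distinct strings of $\cU$ are
then independent and uniform. Consider a list of $j\le K$ pairs that satisfies Conditions~2
and~3 of Definition~\ref{def:sparse}. Conditioning on the labels of $c_1',\dots,c_j'$ shows
that Condition~1 holds with probability $2^{-qj}$. There are at most $n$ regions. So, for
$m\le K+1$, the expected number of collision patterns of size $j$ on $m$ regions is at most
\[
n^m\bigl(m\,n^{o(1)}\bigr)^{2j}\,2^{-qj}\le n^{m-j-2j/K+o(1)}.
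\]
This is at most $n^{-2/K+o(1)}$ when $m=j$, and it is $n^{-1+o(1)}$ when $(j,m)=(K,K+1)$.
Hence some $f$ makes $h$ sparse for $x$. There are $n^{O(K)}$ pairs $(\alpha,f)$, and each
can be tested by running over the $n^{O(K)}$ possible lists.
\end{proof}

Fix such a pair. For any string $u$, define
\[
\phi(u)=\sum_{c}\mathbf{e}_{h(c)}\in\mathbb{F}_2^{\,2^q},
\]
where $c$ runs over the fine blocks of $u$ and $\mathbf{e}_z$ is the unit vector indexed by
$z\in\bits^q$. We identify a binary vector with its support. By Lemma~\ref{lem:three}, an
error pattern of weight $T$ changes $\phi$ in at most $T$ coordinates.

\section{Repairing almost all errors by local search}\label{sec:search}

In this section the decoder knows $h$, the vector $\phi(x)$, and a string $y\in\bits^n$
with $d(x,y)\le T$. Throughout, we write
\[
F=T/\rho+1 .
\]

\subsection{The algorithm}

The algorithm depends on an \emph{offset} $o\in\{0,\dots,\rho-1\}$. Number the fine anchors
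of $y$ from left to right, and cut $y$ just before those whose number is congruent to $o$
modulo $\rho$. This gives a factorization $y=Y_1\cdots Y_J$ into \emph{cells}, where $Y_1$
may be empty. Each cell contains at most $\rho$ fine anchors, and each cell after the first
begins with one.

The string $Y_j$ is an \emph{option} for cell $j$. If $j\ge2$ and $|Y_j|\le L_2+\rho$, then
so is every string that begins with a fine anchor and is within distance $\rho$ of $Y_j$.
Each cell has $n^{o(1)}$ options.

The algorithm maintains one option $Z_j$ for each cell, starting with $Z_j=Y_j$, and the
\emph{discrepancy}
\[
\Delta=\phi(x)+\sum_{j=1}^J\phi(Z_j).
\]
As long as the Hamming weight $|\Delta|$ can be lowered by changing the options of at most
$K$ cells, it makes such a change. It then outputs $\hat x=Z_1\cdots Z_J$, which has length
at most $2n$. Since $|\Delta|\le2n$ at the start, the running time is $n^{O(K)}$.

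\subsection{Analysis of the algorithm}

\begin{proposition}\label{prop:search}
For more than half of the offsets, there is a factorization $x=X_1\cdots X_J$ for which the
set $\mathcal{J}=\{j:X_j\ne Z_j\}$ satisfies
\begin{equation}\label{eq:close}
|\mathcal{J}|=O_K(F)
\qquad\text{and}\qquad
\sum_{j\in\mathcal{J}}\bigl(|X_j|+|Z_j|\bigr)=O_K(FL_2).
\end{equation}
\end{proposition}

\begin{proof}
Fix an alignment of $x$ and $y$ of cost at most $T$. By (F1), at most $T$ fine anchors of
$y$ are not intact. Each anchor is used as a cut by exactly one offset. So, for more than
half of the offsets, at most $2T/\rho$ of the cuts are made at anchors that are not intact.
Fix such an offset.

Let $X_j$ be the source of $Y_j$, and let $e_j$ be the cost of their alignment, so that
$\sum_je_j\le T$. Lemma~\ref{lem:locate}(b) gives
\begin{equation}\label{eq:length}
|X_j|<(\rho+e_j+1)W_1\le L_2\Bigl(\frac12+\frac{e_j}{2\rho}\Bigr).
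\end{equation}
Call cell $j$ \emph{good} if $1<j<J$, $e_j\le\rho$, and the anchors that begin $Y_j$ and
$Y_{j+1}$ are intact. Call it \emph{bad} otherwise. The number of bad cells is at most
$2+T/\rho+4T/\rho\le5F$.

If $j$ is good, then $X_j$ and $X_{j+1}$ begin with fine anchors by (F2). Thus $X_j$ is a
concatenation of fine blocks of $x$. Also, $|X_j|\le L_2$ by~\eqref{eq:length}, so $X_j$ is
an option for cell $j$ and lies in a single region, which we denote by $p(j)$. We call a
good cell \emph{wrong} if $Z_j\ne X_j$ when the algorithm stops. Our goal is to bound the
number of wrong cells.

We first express $\Delta$ as a sum over individual blocks. In the rest of the proof, all
blocks are fine. For every $j$, fix an optimal alignment of $Z_j$ with $X_j$. Its cost is
at most $e_j+\rho$, and by (F2) it assigns to the blocks of $Z_j$ disjoint sources inside
$X_j$. A block of $x$ is regarded as its own source. We call a block \emph{tame} if it is
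within distance $2\rho$ of its source.

If $j$ is good, then all blocks of $X_j$ and $Z_j$ are tame, belong to $\cU_{p(j)}$, and
have length at least $L_1$. By Lemma~\ref{lem:locate}(a), the blocks of $Z_j$ are distinct
as strings, and so are the blocks of $X_j$. The \emph{items of cell $j$} are the strings
that are blocks of exactly one of $X_j$ and $Z_j$. The \emph{stray items} are the blocks of
$x$ that lie outside every good $X_j$, together with the blocks of $Z_j$ for bad $j$, all
counted with multiplicity. With this terminology,
\begin{equation}\label{eq:items}
\Delta=\sum_{\text{items }c}\mathbf{e}_{h(c)}.
\end{equation}

\begin{claim}\label{clm:items}
A wrong cell has at least two items. An item of a good cell differs, as a string, from the
items of all other good cells and from all tame stray items.
\end{claim}

\noindent\emph{Proof of Claim~\ref{clm:items}.}
Let $j$ be good. If cell $j$ had exactly one item, then the lengths of $X_j$ and $Z_j$
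would differ by at least $L_1>2\rho$. This contradicts $d(X_j,Z_j)\le2\rho$.

Suppose that cell $j$ has no items. Then there is a permutation $\pi$ such that the $i$th
block of $Z_j$ equals the $\pi(i)$th block of $X_j$. By Lemma~\ref{lem:locate}(a), the
latter overlaps the source of the former. The sources are disjoint and appear from left to
right, so $\pi$ is nondecreasing. Hence $\pi$ is the identity and $Z_j=X_j$. This proves the
first assertion.

The source of an item of another good cell, or of a stray item, is disjoint from $X_j$. The
second assertion therefore follows from Lemma~\ref{lem:locate}(a).

\medskip
Pair up items that have equal labels until at most one item with each label is left
unpaired. By~\eqref{eq:items}, $|\Delta|$ is the number of unpaired items. Let $\Gamma$ be
the multigraph whose vertices are the wrong cells and which has one edge, possibly a loop,
for each pair in which neither item is stray.

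\begin{claim}\label{clm:forest}
Every component of $\Gamma$ is a tree with at most $K$ vertices.
\end{claim}

\noindent\emph{Proof of Claim~\ref{clm:forest}.}
By Claim~\ref{clm:items}, any $j$ edges of $\Gamma$ that touch $m$ cells form a collision
pattern of size $j$ on $m$ regions. A component with more than $K$ vertices contains a tree
with $K$ edges and $K+1$ vertices. A cycle in a smaller component has $j$ edges and $j$
vertices for some $1\le j\le K$. Both are excluded because $h$ is sparse for $x$.

\begin{claim}\label{clm:touch}
Every component of $\Gamma$ has an item that is paired with a stray item.
\end{claim}

\noindent\emph{Proof of Claim~\ref{clm:touch}.}
A component with $k$ cells has at least $2k$ items, and its $k-1$ edges account for only
$2k-2$ of them. If the claim failed for this component, all of its other items would be
unpaired. Replacing $Z_j$ by $X_j$ in its $k\le K$ cells removes their items
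from~\eqref{eq:items}. This removes whole pairs and at least two unpaired items, so it
lowers $|\Delta|$. The algorithm would then not have stopped.

\begin{claim}\label{clm:stray}
At most $16KF$ items of good cells are paired with stray items.
\end{claim}

\noindent\emph{Proof of Claim~\ref{clm:stray}.}
The alignments of $Z_j$ with $X_j$ for bad $j$ have total cost at most $T+5F\rho\le6F\rho$.
Hence at most $3F$ stray items are not tame.

A tame stray item contains at most one anchor. By Lemma~\ref{lem:locate}(b), its source has
length less than $(2\rho+2)W_1=L_2$. This source starts inside, or at an endpoint of, some
bad $X_j$. So every tame stray item lies in $\cU_p$ for some $p$ in a set of regions whose
size, by~\eqref{eq:length}, is at most
\[
\sum_{j\text{ bad}}\Bigl(\frac{|X_j|}{L_2}+2\Bigr)
\le\frac52\cdot5F+\frac{T}{2\rho}\le13F .
\]
Fix such a $p$, and suppose that $K$ items $c_1,\dots,c_K$ of good cells are paired with
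tame stray items $c_1',\dots,c_K'\in\cU_p$. By Claim~\ref{clm:items}, these pairs form a
collision pattern of size $K$ on $K+1$ regions, which is impossible. The total number of
pairs in question is therefore at most $3F+13KF\le16KF$.

\medskip
By Claims~\ref{clm:forest}--\ref{clm:stray}, there are at most $16K^2F$ wrong cells. Every
$j\in\mathcal{J}$ is wrong or bad, which gives the first bound in~\eqref{eq:close}. The
second follows from~\eqref{eq:length}, from $|Z_j|\le|X_j|+e_j+\rho$, and from
$\sum_je_j\le T\le\rho F$.
\end{proof}

\section{Correcting the remaining errors}\label{sec:cleanup}

The string $\hat x$ is wrong in only $O_K(F)$ stretches, so we can afford $O(\log n)$ bits
for each of them. These stretches may nevertheless contain nearly all of the original
errors, and we cannot afford $\log n$ bits per error. We proceed in two steps. The first
restores the positions of the correct parts of $\hat x$, and the second fills in the rest.

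\begin{proposition}\label{prop:cleanup}
From $x$ and $\alpha$ one can compute, in polynomial time, a string $\sigma'$ with the
following properties. Its length depends only on $n,T,K$ and is
\[
O_K\bigl(\log n+T\sqrt{\log n}\,\log\log n\bigr).
\]
The string $x$ can be recovered in polynomial time from $\sigma'$, $\alpha$, $y$, and any
$\hat x$ that satisfies~\eqref{eq:close}.
\end{proposition}

\subsection{Restoring the positions}

Cut $x$ before each coarse anchor to get $x=C_0C_1\cdots C_m$, where $C_0$ may be empty.
The \emph{signature} of $C_0$ is a special start symbol. For $i\ge1$, the signature of
$C_i$ consists of its first $\ell$ bits. The \emph{record} of $C_i$ consists of its
signature, the signature of $C_{i+1}$ (an end symbol if $i=m$), and the length $|C_i|$. A
record takes $O(\log n)$ bits. We define the pieces and records of $\hat x$ in the same way.

A \emph{common stretch} is a maximal concatenation of consecutive factors $X_j=Z_j$ with
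$j\notin\mathcal{J}$. Call a piece of $x$ or of $\hat x$ \emph{safe} if it begins with a
coarse anchor, is followed by a coarse anchor, and lies in a common stretch together with
that following anchor. Since anchors are disjoint, a safe piece of either string is also a
safe piece of the other, and it has the same record there.

Coarse anchors start at least $L_2$ positions apart. So a factor of length $z$ with index
in $\mathcal{J}$ makes at most $z/L_2+3$ pieces unsafe. By~\eqref{eq:close}, each of $x$
and $\hat x$ has $O_K(F)$ unsafe pieces, and their sets of records differ in $O_K(F)$
elements. We put into $\sigma'$ a sketch of the set of records of $x$ that tolerates this
many differences. By Lemma~\ref{lem:bch}, it takes $O_K(F\log n)$ bits.

The decoder recovers the records of $x$. Their signatures are distinct by (S1). Following
the pointers from the start symbol therefore reveals the record and the position of every
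$C_i$. The decoder now builds a string $\tilde x\in\bits^n$. In the place of $C_i$ it
writes the first piece of $\hat x$ that has the record of $C_i$, or zeros if there is none.
This is correct unless $C_i$ is unsafe or an unsafe piece of $\hat x$ has the record of
$C_i$. Hence $\tilde x$ agrees with $x$ outside $O_K(F)$ substrings, each of length at most
$W_2$.

\subsection{Filling in the missing pieces}

For $0\le i\le M$, cut $x$ into consecutive \emph{level-$i$ pieces} $P_1,P_2,\dots$ of
length $w_0/2^i$, the last of which may be shorter. The pieces of level $M$ have length at
most $\lceil\log n\rceil$. The \emph{table} of level $i$ is the set of pairs $(j,g(P_j))$ if
$i<M$, and the set of pairs $(j,P_j)$ if $i=M$. Its elements take $O(\log n)$ bits.

Since $w_0\ge W_2$, the string $\tilde x$ is wrong on at most $R_0=O_K(F)$ pieces of level
$0$. Put $R_i=4\lfloor T/\rho\rfloor$ for $i\ge1$. For each $i$, we put into $\sigma'$ the
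sketch $\Sk_{2R_i}$ of the table of level $i$. These sketches take
$O_K(F\log n+M(T/\rho)\log n)$ bits in total. Together with the sketch of the records, this
gives the length claimed in Proposition~\ref{prop:cleanup}.

\begin{proof}[Proof of Proposition~\ref{prop:cleanup}]
We show by induction that, for each $i\le M$, the decoder can compute an estimate of $x$
that is wrong on at most $R_i$ pieces of level $i$. For $i=0$, the estimate is $\tilde x$.
Given such an estimate, Lemma~\ref{lem:bch} recovers the table of level $i$. For $i=M$,
this table determines $x$.

Let $i<M$. Say that a substring $Y$ of $y$ \emph{fits} piece $j$ if some string $c$
satisfies
\[
|c|=|P_j|,\qquad g(c)=g(P_j),\qquad d(c,Y)\le\rho .
\]
The decoder can test this, and find such a $c$, by enumeration. By dynamic programming, it
finds a largest set of pieces that are fitted by disjoint substrings of $y$ appearing in
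the same order as the pieces. For each piece in this set, it takes the corresponding $c$ as
its new estimate. It fills the other pieces with zeros.

Apply (F2) to the factorization of $x$ into level-$i$ pieces. All but at most
$\lfloor T/\rho\rfloor$ of the pieces are within distance $\rho$ of their sources in $y$,
and these sources fit them. So the chosen set omits at most $\lfloor T/\rho\rfloor$ pieces.

Next, extend the chosen substrings to a factorization of $y$ and apply (F2) again. All but
at most $\lfloor T/\rho\rfloor$ of them are within distance $\rho$ of their sources in $x$.
For each of those, the string $c$ is within distance $2\rho$ of a substring of $x$ of
length at most $w_0+2\rho\le2w_0$, so $c\in\cU$. Since $P_j\in\cU$ and $g$ is injective on
$\cU$, we get $c=P_j$.

The new estimate is thus wrong on at most $2\lfloor T/\rho\rfloor$ pieces of level $i$, and
hence on at most $R_{i+1}$ pieces of level $i+1$.
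\end{proof}

\section{The encoding and decoding procedures}\label{sec:code}

We now assemble the code and prove Theorem~\ref{thm:main}. Given $\eps$, put
$K=\lceil4/\eps\rceil$ and $R=T+\lceil T/L_1\rceil+2$.

\subsection{Encoding}

Given a message in $\bits^{n-1}$, the encoder proceeds as follows.
\begin{enumerate}
\item It maps the message to $x\in\cS$ using Lemma~\ref{lem:struct}.
\item It finds $(\alpha,f)$ using Lemma~\ref{lem:hash}.
\item It forms $\sigma=(\alpha,f,\Sk_R(\phi(x)),\sigma')$, where $\sigma'$ is given by
Proposition~\ref{prop:cleanup}.
\item It outputs $x\,E(\sigma)$, where $E$ is the encoder of Lemma~\ref{lem:inner} with
$D=T$.
\end{enumerate}

The pair $(\alpha,f)$ takes $O(K\log n)$ bits. Since $L_1\ge\log n$, the sketch of $\phi(x)$
takes
\[
(q+1)R=(1+2/K)\,T\log n+O(T+\log n)
\]
bits. In particular, $4T\le|\sigma|=O_K(T\log n)$. Lemma~\ref{lem:inner} therefore applies,
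and it adds $O_K(T(\log\log n)^2)$ bits. The total redundancy is
\[
1+|E(\sigma)|=(1+2/K)\,T\log n+O_K\bigl(\log n+T\sqrt{\log n}\,\log\log n\bigr).
\]
As $2/K\le\eps/2$, this is at most $(1+\eps)T\log n+O_K(\log n)$ for large $n$.

\subsection{Decoding}

Suppose that the codeword suffers $t$ indels and $s$ substitutions, where $3t+4s\le T$.
The received word has the form $y'z'$, where $y'$ and $z'$ arise from $x$ and $E(\sigma)$,
respectively, by at most $t$ indels and $s$ substitutions.

Let $y$ consist of the first $n$ received symbols, and let $z$ consist of the last
$|E(\sigma)|$ received symbols. Both are well defined, because $t\le n$ and
$t\le|E(\sigma)|$. One of $y$ and $y'$ is a prefix of the other, and their lengths differ
by at most $t$. The same holds for $z$ and $z'$, with suffixes in place of prefixes. A
substitution can be simulated by two indels, so
\[
d(x,y)\le2t+2s\le T
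\qquad\text{and}\qquad
d(E(\sigma),z)\le T .
\]
The decoder proceeds as follows.
\begin{enumerate}
\item It recovers $\sigma$ from $z$ using Lemma~\ref{lem:inner}. It now knows $g$ and $h$.
\item It recovers $\phi(x)$ from $\Sk_R(\phi(x))$ and $\phi(y)$. This is possible because
Lemma~\ref{lem:three} gives
\[
|\phi(x)+\phi(y)|\le3t+4s+\lceil t/L_1\rceil+2\le R .
\]
\item For each of the $\rho$ offsets, it runs the local search of Section~\ref{sec:search}
and then the procedure of Proposition~\ref{prop:cleanup}. A run that fails, or exceeds the
time bound of that procedure, is discarded.
\item By Propositions~\ref{prop:search} and~\ref{prop:cleanup}, more than half of the $\rho$
runs return $x$. The decoder takes the majority and inverts the map of
Lemma~\ref{lem:struct}.
\end{enumerate}
Every step of the encoder and decoder is deterministic and takes time $n^{O(K)}$, uniformly
in $T$. This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:indels}.\hfill$\square$

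\begin{remark}
The coefficient $3$ is the product of two factors: the number of labels that an indel can
change, and the label length divided by $\log n$. The second factor must exceed $1$ in the
count of Lemma~\ref{lem:hash}. The first equals $2$ for every indel that neither creates
nor destroys an anchor. A cheaper treatment of the other indels would be one route to the
Gilbert--Varshamov coefficient.
\end{remark}

\appendix[Efficient encoding into $\cS$]

We prove Lemma~\ref{lem:struct} with the signed counting method of~\cite{GSY26}. We first
define a polynomial-size family of \emph{bad events}, such that every string that avoids
all of them lies in $\cS$.

For each pair of distinct positions, one bad event is that the substrings of length $\ell$
starting there are equal. It is described by $\ell$ independent linear equations over
$\mathbb{F}_2$, so it has probability $2^{-\ell}$ for a uniform $x\in\bits^n$. These
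probabilities add up to at most $\binom n22^{-\ell}\le1/8$.

For $L\in\{L_1,L_2\}$, split each substring of length $W(L)$ into $W(L)/L$ consecutive slots
of length $L$. The corresponding bad event is that no slot is an $L$-anchor. Since
$2L\le2^r\le4L$, a uniform slot is an anchor with probability at least
\[
2^{-2r-4}(1-L2^{-r})\ge2^{-9}L^{-2}.
\]
There are $2^{10}L^2\lceil\log n\rceil$ slots, so the event has probability at most
$e^{-2\log n}\le n^{-2}$. There are at most $2n$ events of this kind. Altogether, the
probabilities of the bad events add up to at most $1/2$.

For a string $u$ of length at most $n$, define
\[
N(u)=2^{n-|u|}-\sum_{B}\bigl|\{x\in B:\ u\text{ is a prefix of }x\}\bigr|,
\]
where $B$ runs over the bad events. Each term can be computed in polynomial time. For the
first kind of event we use Gaussian elimination. For the second kind we take a product over
the slots, and we count the anchors that have a given prefix by dynamic programming on the
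length of the current run of zeros.

We have $N(u)=N(u0)+N(u1)$ for $|u|<n$, and $N(u)\ge2^{n-1}$ for the empty string $u$. For
$|u|=n$ we have $N(u)\le1$, with equality exactly when $u$ avoids all bad events.

To encode, view the message as an integer $k$ with $0\le k<2^{n-1}$, and start from the
empty string $u$. While $|u|<n$, let $a=\max\{N(u0),0\}$. If $k<a$, append $0$ to $u$.
Otherwise append $1$ and replace $k$ by $k-a$. The inequality $0\le k<N(u)$ is preserved,
since $N(u)-a\le N(u1)$. At the end, we therefore have $N(u)=1$ and $k=0$, and so
$u\in\cS$. The message equals the sum of the values $a$ at the steps where a $1$ was
appended, and this sum can be computed from $u$ in polynomial time.\hfill$\square$

\end{document}
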